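\documentclass[10pt,a4paper]{article}
\usepackage{amssymb,amsmath,amsfonts,amsthm}
\usepackage[margin=2.7cm]{geometry}

\title{Global existence and uniqueness for the infinite\\ quantum Lennard-Jones gas in the plane}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{remark}{Remark}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{theorem}{Theorem}
\newcommand{\R}{\mathbb{R}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\ad}{\mathrm{ad}}
\newcommand{\Tr}{\mathrm{Tr}\,}
\newcommand{\Imag}{\mathrm{Im}\,}
\newcommand{\pf}{\smallskip\noindent{\bf Proof.} }

\begin{document}
\maketitle

\section{Introduction}

In this paper we construct the time evolution of an infinite system of bosons or fermions which move in the plane and interact through a pair potential of Lennard-Jones type. This is the usual model for a monolayer of atoms such as helium. For finitely many particles the evolution is provided by the spectral theorem. At positive density the particle number and the energy are infinite and, as the Schr\"odinger equation has no maximal speed, it is not clear that the energy in a bounded region stays finite for any positive time.

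\smallskip
The existence of the dynamics of continuous quantum systems at positive density is an old problem, see \cite[Section 6.3]{BR}. Out of equilibrium, and without an ultraviolet cut-off, it was solved only very recently, by Lemm, Lu and Singh \cite{LLS}, for fermions in one dimension with a smooth, non-negative potential of finite range. Their proof uses a form of the Pauli principle that is special to the line, and they leave open the cases of bosons and of higher dimension. Here we treat both statistics in dimension two, and we allow a singular core and an attractive tail with power decay. To our knowledge no non-equilibrium result was available for such potentials in any dimension.

\smallskip
We first show that a bound on the macroscopic energy density is preserved for all times, uniformly in the number of particles, and that all the moments of the local energy remain bounded (Theorem \ref{thm:prop}). We then deduce that the evolution has a thermodynamic limit, which is the unique solution of the Liouville equation of the infinite system, and that these limits form a one-parameter group (Theorem \ref{thm:dyn}). The initial state need not be translation invariant, dilute, or close to equilibrium.

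\medskip
Most of the work goes into the first result. Its classical counterpart is due to Fritz and Dobrushin \cite{FD}, from whom we take the following count. A disc of radius $R$ holds an energy of order $R^2$. Even if all of it is given to one particle, that particle has speed of order $R$ and needs a time of order one to cross the disc. Thus dimension two is critical. The classical proof follows each trajectory, with its own maximal speed, and this has no quantum analogue. Moreover, the derivative of a moment of the local energy involves a higher moment. We work instead with the spectral tails of the local energies at all scales. The singular force enters the energy flux only through $|x||\nabla w|$, and each further commutator with the local energy gains a negative power of $R$. This gives a linear differential inequality for a weighted supremum of the tails, on a time interval that depends only on the energy density. A second argument shows that the energy density has not increased, so that the first one can be repeated.

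\medskip
For classical particles the non-equilibrium dynamics was constructed by Lanford \cite{La} in dimension one, in \cite{FD} in dimension two, and by Caglioti, Marchioro and Pulvirenti \cite{CMP} in dimension three for bounded potentials. For continuum fermions with a regularized interaction there is a $C^*$-dynamics \cite{NT,GNRS,HLS}. Without regularization the CAR algebra is in general not invariant \cite{Si2}, which is a reason for evolving states rather than observables. Invariant extensions of the algebra of observables were built in \cite{Bu,Si1}, by estimates at fixed particle number. In equilibrium, subsequential limits of Green's functions can be obtained by compactness \cite{BR,Pa}. Our passage from moment bounds to the thermodynamic limit follows the truncation method developed for lattice bosons \cite{KVS,DLL} and used in \cite{LLS}. Moving spectral cut-offs, and the iteration of the resulting inequalities, come from the propagation estimates of Sigal and Soffer; see \cite{FLS} for their use in many-body problems.

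\medskip
We now describe the system. Let $\mathcal F$ be the Bose or the Fermi Fock space over $L^2(\R^2)$. On the $n$-particle sector the Hamiltonian is
\begin{equation}
H=-\sum_{i=1}^n\Delta_i+\sum_{i<j}w(x_i-x_j).
\end{equation}
We fix $k>2$ and $a>4$, and denote $v(r)=r^{-k}$ for $r\le1$ and $v(r)=r^{-a}$ for $r\ge1$. Throughout the paper $w$ is real, even, smooth away from the origin, and for some $c>0$, $r_0\in(0,1]$ and all $\alpha$,
\begin{equation}
|\partial^\alpha w(x)|\le C_\alpha|x|^{-|\alpha|}v(|x|),\qquad w(x)\ge c|x|^{-k}\ \text{ for }|x|\le r_0.
\label{w}
\end{equation}
The main example is $w(x)=c_1|x|^{-12}-c_2|x|^{-6}$ with $c_1>0$. Hard cores and weaker singularities are not covered, and we make no claim in dimension three. We denote
$$\delta=1-2/k\in(0,1).$$

\smallskip
\noindent{\bf Notations and conventions.} We write $B(x,r)$ for open discs, and $B_r=B(0,r)$. For an open set $\Lambda$ we have $\mathcal F=\mathcal F(\Lambda)\otimes\mathcal F(\Lambda^c)$. The algebra $\mathfrak A(\Lambda)$ consists of the bounded operators on the first factor (the even ones, for fermions), and $\mathfrak A=\bigcup_r\mathfrak A(B_r)$. Algebras of disjoint sets commute. A {\it state} is a linear functional on $\mathfrak A$ which is given by a density matrix on each $\mathfrak A(B_r)$.

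For a density matrix $\rho$ on $\mathcal F$ we let $\rho(t)=e^{-itH}\rho e^{itH}$ and $\Psi(t)=e^{-itH}\rho^{1/2}$. We treat $\Psi$ as a vector-valued wave function, with the Hilbert--Schmidt norm. Scalar products are antilinear on the left. Spectral projections are written $\one(X>s)$, and $\ad_XT=[X,T]$. For $X$ self-adjoint and $T$ bounded, estimates of $\|\ad_X^jT\|$ for all $j$ include the assertion that $s\mapsto e^{isX}Te^{-isX}$ is smooth in norm. We abbreviate $\phi_i=\phi(x_i)$, $w_{ij}=w(x_i-x_j)$ and $v_{ij}=v(|x_i-x_j|)$. Constants never depend on the number of particles, and $O(R^{-\infty})$ means $O(R^{-m})$ for every $m$.

\section{The local energy and apriori estimates}

For a smooth weight $\phi:\R^2\to[0,1]$ we denote
$$n_\phi=\sum_i\phi_i,\qquad K_\phi=-\sum_i\nabla_i\cdot\phi_i^2\nabla_i,\qquad W_\phi=\sum_{i<j}\phi_i\phi_jw_{ij}+b\,n_\phi,$$
and we define the local energy $E_\phi=K_\phi+W_\phi$. The constant $b$ comes from the following weighted form of the classical stability criterion \cite{Ru}.

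\begin{lemma}\label{lem:stab}
There exist $b,c,C>0$, independent of $\phi$, such that
$$c\Big(\sum_{i<j}\phi_i\phi_jv_{ij}+n_\phi\Big)\le W_\phi\le C\Big(\sum_{i<j}\phi_i\phi_jv_{ij}+n_\phi\Big).$$
\end{lemma}

\pf The upper bound is clear. For small $c$ we have $w-cv\ge c|x|^{-k}\one(|x|\le r_0)-C(1+|x|)^{-a}$. We tile the plane with squares $\Delta$ of side $d\le r_0/2$ and let $Q_\Delta=\sum_{x_i\in\Delta}\phi_i$. Keeping the repulsion only inside each square, and using Schur's test for the attraction, we get
$$\sum_{i<j}\phi_i\phi_j(w_{ij}-cv_{ij})\ge c'd^{-k}\Big(\sum_\Delta Q_\Delta^2-n_\phi\Big)-Cd^{-2}\sum_\Delta Q_\Delta^2.$$
Since $k>2$ we can fix $d$ with $c'd^{-k}\ge Cd^{-2}$. We then take $b=c'd^{-k}+c$. $\Box$

\medskip
We fix a weight $\chi_{0,1}$ which equals $1$ on $B_1$ and is positive exactly on $B_2$. We let $\chi_{x,R}(y)=\chi_{0,1}((y-x)/R)$, and write $E_{x,R}$ and $n_{x,R}$ for the corresponding operators.

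The operator $E_\phi$ is defined by its quadratic form, on the set of $\psi$ with $\phi_i\nabla_i\psi\in L^2$ and $W_\phi^{1/2}\psi\in L^2$; similarly for $K_\phi$. For the weight $\phi=1$ the identity $E_1=H+b\,n_1$ defines $H$. If $\phi=1$, or if $\{\phi>0\}$ is a disc $B$, then a form core is given by the $C_c^\infty$ functions that vanish near the sets $x_i=x_j$ and $x_i\in\partial B$. To see this, one truncates $\psi$ in size and at infinity, cuts off at distance $\epsilon$ from $\partial B$ (where $\phi=O(\epsilon)$), cuts off logarithmically near the collisions (which have codimension two), and mollifies. In particular $E_\phi$ and $K_\phi$ act only in $\mathcal F(B)$.

We denote by $|(\phi\nabla)^j\psi|$ the Euclidean norm of the tensor obtained by applying to $\psi$ all the products of $j$ components of the vector fields $\phi_i\nabla_i$. The next proposition contains the operator estimates that we need. It holds on $L^2(\R^{2n})$, hence for both statistics. Its proof is technical and is given in the appendices.

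\begin{proposition}\label{prop:op}
(i) Let $\phi=1$ or $\phi=\chi_{x,R}$ with $R\ge1$. For all integers $s,j\ge0$,
\begin{equation}
\big\|(1+W_\phi)^{s/2}|(\phi\nabla)^j\psi|\big\|\le C\|(1+E_\phi)^{s+j}\psi\|.
\label{ell}
\end{equation}
(ii) Let $N,R\ge1$, and let $\phi=1$ or $\phi=\chi_{x,R'}$ with $R'\ge4R$. Let $X$ be $N^{-2}E_{x,R}$ or $N^{-2}n_{x,R}$, and let $Y=N^{-2}E_\phi$, $h=N^{-\delta}$. For every $m$ there exists $M$ such that
\begin{equation}
\|X^m\psi\|\le C\|(1+Y)^M\psi\|.
\label{dom}
\end{equation}
For real $f\in C_c^\infty(\R)$ and $j\ge1$ we have
\begin{equation}
\|\ad_X^jf(Y)\|\le C(NR)^{-1}h^{j-1}.
\label{com}
\end{equation}
If $U$ is a real function on $\R^{2n}$ with $\sum_{|\alpha|=q}|\partial^\alpha U|\le C_q$ for all $q\ge0$, then
\begin{equation}
\|\ad_X^j(Uf(Y))\|\le Ch^j.
\label{comU}
\end{equation}
The constants are independent of $n,x,N,R,R'$.
\end{proposition}

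We call a density matrix {\it regular} if $\Tr\rho E_1^m<\infty$ for all $m$. This property is preserved by the evolution. By (\ref{ell}), it implies that $\Psi$ belongs to the space $\mathcal D$ of vectors with $(1+W_1)^s|\nabla^j\Psi|\in L^2$ for all $s,j$. On $\mathcal D$ all the differential operators below act by their formal expressions, and they preserve $\mathcal D$.

By a {\it local term of size $J$} we mean an operator
$$\sum_ic(x_i)\partial_i^\alpha\qquad\text{or}\qquad\sum_{i\ne j}c(x_i,x_j)\partial_i^\alpha,\qquad|\alpha|\le3.$$
In the first case $c$ is supported in a closed unit disc and $|\partial^\beta c|\le C_\beta J$. In the second it is supported in a product of two such discs and $|\partial^\beta c(x,y)|\le C_\beta J(1+|x-y|^{-1})^{k+1+|\beta|}$.

\begin{proposition}\label{prop:words}
Let $\Psi\in\mathcal D$ satisfy $\sup_x\|(1+E_{x,r})^m\Psi\|\le C_{m,r}$ for all integers $m,r\ge1$. If $D_1,\dots,D_p$ are local terms of sizes $J_1,\dots,J_p$, then
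$$\|D_1\cdots D_p\Psi\|\le C_pJ_1\cdots J_p,$$
with $C_p$ independent of the position of their supports.
\end{proposition}

\pf At most $2p$ unit discs are involved. Merging nearby discs repeatedly, we cover them by at most $2p$ discs $B(y_s,r_s)$, with integer radii $r_s\le C_p$, such that the discs $B(y_s,2r_s)$ are disjoint. Let $\phi^s=\chi_{y_s,r_s}$. The number of particles in $B(y_s,r_s)$, and their inverse distances, are bounded by $C(1+W_{\phi^s})$. The Leibniz rule therefore gives, for some $M=M(p)$,
$$|D_1\cdots D_p\Psi|\le CJ_1\cdots J_p\prod_s(1+W_{\phi^s})^M\sum_{j_s\le M}\Big|\prod_s(\phi^s\nabla)^{j_s}\Psi\Big|.$$
We apply (\ref{ell}) in each of the tensor factors $\mathcal F(B(y_s,2r_s))$. This bounds the norm by a multiple of $\|\prod_s(1+E_{y_s,r_s})^{3M}\Psi\|$. These factors commute, and we conclude by H\"older's inequality. $\Box$

\section{Propagation of the energy density in $2$D}

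We say that a family $\mathcal S$ of regular density matrices has {\it energy density at most $A$} if, for all $A'>A$ and all $m$,
\begin{equation}
\sup_{\rho\in\mathcal S}\ \sup_{x\in\R^2,\,R\ge1}R^m\,\Tr\rho\,\one(E_{x,R}>A'R^2)<\infty.
\label{dens}
\end{equation}
No uniform bound on the total energy or on the number of particles is required. By Chebyshev's inequality, (\ref{dens}) holds if the energy is extensive and its fluctuations are not: it is enough that $e_{x,R}=\Tr\rho E_{x,R}$ satisfies, for some $\epsilon>0$ and all $m$,
\begin{equation}
e_{x,R}\le AR^2,\qquad\Tr\rho\,(E_{x,R}-e_{x,R})^{2m}\le C_mR^{2m(2-\epsilon)}.
\label{fluct}
\end{equation}
Normal fluctuations correspond to $\epsilon=1$. Examples are given in Proposition \ref{prop:ex}.

\begin{theorem}\label{thm:prop}
Assume (\ref{w}), and let $\mathcal S$ have energy density at most $A\ge0$. Then for every $t_*>0$ the family $\{\rho(t):\rho\in\mathcal S,\ |t|\le t_*\}$ has energy density at most $A$. Moreover, for all $m,r\ge1$,
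\begin{equation}
\sup_{\rho\in\mathcal S}\ \sup_{|t|\le t_*}\ \sup_{x\in\R^2}\Tr\rho(t)E_{x,r}^m<\infty.
\label{moments}
\end{equation}
\end{theorem}

The factor $R^{-1}$ in (\ref{com}), on which the proof depends, comes from a cancellation in the energy flux.

\begin{lemma}\label{lem:flux}
If $\phi=1$ near the support of the weight $\chi$, then
$$[E_\chi,E_\phi]=\sum_i\big[-\nabla_i\cdot\chi_i^2\nabla_i+b\chi_i,\,-\Delta_i\big]-\sum_{i\ne j}\big(2\beta_{ij}\cdot\nabla_i+\mathrm{div}_i\beta_{ij}\big),$$
where
$$\beta_{ij}=\phi_j\big(\chi_i(\chi_i-\chi_j)\nabla w(x_i-x_j)-\chi_j\nabla\chi(x_i)\,w_{ij}\big).$$
\end{lemma}

\pf The one-particle terms give the first sum. For a function $u$ we have $[-\nabla\cdot\chi^2\nabla,u]=-2\beta\cdot\nabla-\mathrm{div}\,\beta$, with $\beta=\chi^2\nabla u$. Hence the pair terms of $[K_\chi,W_\phi]-[K_\phi,W_\chi]$ give the second sum, with
$$\beta_{ij}=\chi_i^2\nabla_i(\phi_i\phi_jw_{ij})-\phi_i^2\nabla_i(\chi_i\chi_jw_{ij}).$$
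This is the stated expression, because $\phi_i=1$ near the support of $\chi_i$ and $\chi_j=\phi_j\chi_j$. $\Box$

\begin{remark}
For $\chi=\chi_{x,R}$ we have $|\beta_{ij}|\le CR^{-1}\phi_i\phi_jv_{ij}$, so that $\beta_{ij}$ is no more singular than the potential. The parameter $h$ in (\ref{com}) has a simple meaning. Two particles with energy $N^2$ stay at distance at least of order $N^{-2/k}$, and $h$ is the ratio between their wavelength $N^{-1}$ and this distance.
\end{remark}

\subsection{Commutators and spectral localization}

We will use the following standard facts.

\begin{lemma}\label{lem:tools}
Let $X$ be self-adjoint, and let $T$ be bounded, with $s\mapsto e^{isX}Te^{-isX}$ smooth in norm.

(i) If $I,I'$ are half-lines at distance $\tau>0$, then $\|\one_I(X)T\one_{I'}(X)\|\le\tau^{-j}\|\ad_X^jT\|$.

(ii) If $G'\in C_c^\infty(\R)$ then, with a constant which is invariant under translations of $G$,
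$$\|[T,G(X)]\|\le C_G\|\ad_XT\|,\qquad\|[T,G(X)]-[T,X]G'(X)\|\le C_G\|\ad_X^2T\|.$$

(iii) If $T=T^*$ and $\|\ad_X^jT\|\le C_j\epsilon^j$ for $j\ge1$, then $\|\ad_X^jf(T)\|\le C_{j,f}\,\epsilon^j$ for $f\in C_c^\infty(\R)$.
\end{lemma}

\pf For (i) we may take $I=[\tau,\infty)$, $I'=(-\infty,0]$, and iterate the identity
$$\one_I(X)T\one_{I'}(X)=\int_0^\infty e^{-sX}\one_I(X)[X,T]\one_{I'}(X)e^{sX}\,ds.$$
For (ii) we write $G'(\lambda)=\int e^{is\lambda}\widehat g(s)\,ds$. Both bounds follow from
$$[T,G(X)]=\int\widehat g(s)\int_0^1e^{i\tau sX}[T,X]e^{i(1-\tau)sX}\,d\tau\,ds.$$
For (iii), Duhamel's formula gives $\|\ad_X^je^{isT}\|\le C(1+|s|)^j\epsilon^j$, and we use Fourier inversion. $\Box$

\subsection{Proof of Theorem \ref{thm:prop}}

We consider $t\ge0$; the proof for $-H$ is the same. We fix $\rho\in\mathcal S$ and an integer $m>4+8/\delta$. We let $A_1=A+3$ and
$$\mathcal M(t)=1+\sup_{x\in\R^2,\,R\ge1}R^m\|\one(E_{x,R}>A_1R^2)\Psi(t)\|.$$
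This function is lower semicontinuous. It is bounded, by (\ref{dom}) with $\phi=1$, $N=1$ and the conservation of $E_1$, but that bound depends on $\rho$. All the constants below are uniform in $\rho\in\mathcal S$.

\medskip
\noindent{\it Step 1. Estimates of the spectral tails}

\smallskip
We claim that there exists $C_1$ such that, for all $x$ and all $r\ge1$,
\begin{align}
\|\one(E_{x,r}>\lambda)\Psi\|&\le C\mathcal M\lambda^{-m/2}\quad\text{ for }\lambda\ge A_1r^2,\label{tailE}\\
\|\one(n_{x,r}>\lambda)\Psi\|&\le C\mathcal M\lambda^{-m/2}\quad\text{ for }\lambda\ge C_1r^2.\label{tailn}
\end{align}
Let $N\ge4r$, let $X$ be $N^{-2}E_{x,r}$ or $N^{-2}n_{x,r}$, and let $Y=N^{-2}E_{x,N}$. We take $\Pi=\one(Y\le A_1)$ and $T=f(Y)$, where $f\in C_c^\infty$ equals $1$ on $[0,A_1]$. Then $\Pi=T\Pi$, and $\|XT\|\le C_0$ by (\ref{dom}). We denote $p(s)=\|\one(X>s)\Pi\|$. Inserting $\one(X>s)+\one(X\le s)$ between $T$ and $\Pi$, and using (\ref{com}) and Lemma \ref{lem:tools}(i), we get
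$$p(s+\tau)\le\tfrac12p(s)+C_j(h/\tau)^j\qquad\text{for }s\ge2C_0.$$
We take $\tau=h^{1/2}$ and iterate $\lfloor1/\tau\rfloor$ times. This gives $p(2C_0+1)=O(N^{-\infty})$, hence
$$\|\one(X>2C_0+1)\Psi\|\le\|(1-\Pi)\Psi\|+O(N^{-\infty})\le C\mathcal MN^{-m}.$$
Both claims follow for $\lambda\ge C_1r^2$, with $C_1=16(2C_0+1)$. For $A_1r^2\le\lambda\le C_1r^2$, (\ref{tailE}) follows from the definition of $\mathcal M$.

\medskip
\noindent{\it Step 2. The splitting of the Hamiltonian}

\smallskip
The estimates that follow are uniform in the centre $x$, which we take to be $0$. We may assume that $R$ is large. We denote
$$X=R^{-2}E_{0,R},\quad\phi=\chi_{0,4R},\quad E=E_\phi,\quad\eta=R^{-\delta/2},\quad\varepsilon=\mathcal M(t)R^{-m}.$$
With this normalization of $X$, (\ref{com}) gives, for $N\ge R$ and $j\ge1$,
\begin{equation}
N^2\|\ad_X^jf(E/N^2)\|\le C(N/R)^3\big((N/R)^2\eta^2\big)^{j-1}.
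\label{com2}
\end{equation}

Let $A<\sigma<\sigma'$ and $c_A\ge0$. We obtain $F$ by an affine change of variable from the smooth step which equals $(1+e^{1/s-1/(1-s)})^{-1}$ on $(0,1)$, so that $F$ rises from $0$ to $1$ on $[(\sigma+\sigma')/2,\sigma']$. We let $G=F^2$. Then $G'=g^2$ with $g\in C_c^\infty$, and $G'\le CF$. From now on $F,G,G',g$ stand for these functions of $X-c_At$, and
$$P=\one(X>\sigma+c_At),\qquad u(t)=\|F\Psi(t)\|^2,\qquad\mathcal R=u+\varepsilon^2+\eta\|P\Psi\|^2.$$
The spectral supports of $F$ and $1-P$ are separated by a fixed gap, so that Lemma \ref{lem:tools}(i) applies to them.

Let $\tilde\chi$ be a cut-off at scale $R$ which equals $1$ on $B_{2R}$ and is supported in $B_{3R}$. We denote
$$U=\sum_{i\ne j}\tilde\chi_i(1-\phi_j)w_{ij}.$$
In $H-E-U$ the kinetic terms vanish on $B_{4R}$, and the coefficient of $w_{ij}$ vanishes if $x_i$ or $x_j$ lies in $B_{2R}$. Thus $H-E-U$ is a symmetric operator acting in $\mathcal F(B_{2R}^c)$, minus $b$ times the number of particles in $B_{2R}$. Since $G$ acts in $\mathcal F(B_{2R})$ and preserves that number, $\langle G\Psi,(H-E-U)\Psi\rangle$ is real. We obtain
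\begin{equation}
u'=-c_A\|g\Psi\|^2+2\Imag\langle G\Psi,E\Psi\rangle+2\Imag\langle G\Psi,U\Psi\rangle.
\label{du}
\end{equation}

\medskip
\noindent{\it Step 3. Estimate of the long range part}

\smallskip
Let $\mathcal N_l$ be the number of particles in $B_{2^lR}$, and let $\nu=\sum_{l\ge3}(2^lR)^{-a}\mathcal N_l^2$. Then $|U|\le C\nu$. As $a>4$ and $R$ is large, the terms with $\mathcal N_l\le C_1(2^lR)^2$ contribute at most $1/2$ to $\nu$. Since $\mathcal N_l\le n_{0,2^lR}$ and $m>4$, (\ref{tailn}) gives
$$\|\nu\one(\nu>1)\Psi\|\le2\sum_{l\ge3}(2^lR)^{-a}\big\|\mathcal N_l^2\one\big(\mathcal N_l>C_1(2^lR)^2\big)\Psi\big\|\le C\mathcal M\sum_{l\ge3}(2^lR)^{4-a-m}\le C\varepsilon.$$
Let $T=U\one(\nu\le1)f(E/R^2)$, where $f\in C_c^\infty$ equals $1$ on $[0,16A_1]$. It follows that $\|(U-T)\Psi\|\le C\varepsilon$.

The operators $X$ and $E$ act only on the particles in $B_{8R}$. We may therefore fix their number $n=\mathcal N_3$ and the positions of all the others, and this fixes $\nu$. As a function of the $n$ positions, extended to $\R^{2n}$ by the same formula, $U$ satisfies $\sum_{|\alpha|=q}|\partial^\alpha U|\le C_q\nu$. Hence $\|T\|\le C$, and (\ref{comU}) with $N=R$ gives $\|\ad_X^jT\|\le C\eta^j$. By Lemma \ref{lem:tools},
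$$\|FT\Psi\|\le\|TF\Psi\|+\|[F,T]P\Psi\|+\|FT(1-P)\|\le C\big(\|F\Psi\|+\eta\|P\Psi\|+\varepsilon\big).$$
Consequently, for any value of $c_A$,
\begin{equation}
|\langle G\Psi,U\Psi\rangle|\le C\mathcal R.
\label{estU}
\end{equation}

\medskip
\noindent{\it Step 4. Estimates of the high and the low energies}

\smallskip
We choose real $\theta_0,\theta\in C_c^\infty$, depending only on $A$, such that $\mathrm{supp}\,\theta\subset(4A_1,\infty)$ and $\theta_0(s)+\sum_{l\ge1}\theta(4^{-l}s)^2=1$ for $s\ge0$. With $N_l=2^lR$ and $\gamma(s)=\sqrt s\,\theta(s)$ we have
$$E=T_0+\sum_{l\ge1}N_l^2\Gamma_l^2,\qquad T_0=E\,\theta_0(E/R^2),\qquad\Gamma_l=\gamma(E/N_l^2).$$
By (\ref{tailE}) with $r=4R$ we have $\|\Gamma_l\Psi\|\le C2^{-lm}\varepsilon$.

If $4^l\eta>1$, then $R^2\le2^{8l/\delta}$, and we simply write
$$N_l^2|\langle G\Psi,\Gamma_l^2\Psi\rangle|\le C2^{l(2+8/\delta-m)}\varepsilon\|F\Psi\|.$$
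If $4^l\eta\le1$, then $N_l^2\|\ad_X^j\Gamma_l\|\le C8^l\eta^{j-1}$ by (\ref{com2}). We split $\Psi=P\Psi+(1-P)\Psi$, and use Lemma \ref{lem:tools}(ii) for the first part and Lemma \ref{lem:tools}(i) for the second. This gives
$$N_l^2\|[\Gamma_l,G]\Psi\|\le C8^l\big(\|G'\Psi\|+\eta\|P\Psi\|+\varepsilon\big).$$
Now $\Imag\langle G\Psi,\Gamma_l^2\Psi\rangle=\Imag\langle[\Gamma_l,G]\Psi,\Gamma_l\Psi\rangle$ and $\|G'\Psi\|\le C\|F\Psi\|$. By the choice of $m$ both series converge, and
\begin{equation}
\sum_{l\ge1}N_l^2\big|\Imag\langle G\Psi,\Gamma_l^2\Psi\rangle\big|\le C\mathcal R.
\label{esthigh}
\end{equation}

For the low energies, (\ref{com2}) with $N=R$ gives $\|\ad_X^jT_0\|\le C_j\eta^{j-1}$. We now choose $c_A\ge1$ such that $\|\ad_XT_0\|\le c_A$ for all $R$. This constant depends only on $A$ and $w$, and not on $m$, $\sigma$, $\sigma'$ or $\mathcal S$. By Lemma \ref{lem:tools}(ii) we have $i[T_0,G]=g\,i[T_0,X]\,g+O(\eta)$ in norm. Using also Lemma \ref{lem:tools}(i), we get
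\begin{equation}
2\Imag\langle G\Psi,T_0\Psi\rangle=\langle P\Psi,i[T_0,G]P\Psi\rangle+O(R^{-\infty})\le c_A\|g\Psi\|^2+C\mathcal R.
\label{estlow}
\end{equation}

\medskip
\noindent{\it Step 5. The estimate for short times}

\smallskip
Relations (\ref{du})--(\ref{estlow}) give $u'\le C\mathcal R$, and $u(0)=O(R^{-\infty})$ by (\ref{dens}). We let $t_0=1/c_A$ and $\pi(\sigma,t)=\|\one(X>\sigma+c_At)\Psi(t)\|^2$. For $t\le t_0$, Gronwall's lemma gives
$$\pi(\sigma',t)\le CR^{-2m}\Big(1+\int_0^t\mathcal M^2\,ds\Big)+C\eta\int_0^t\pi(\sigma,s)\,ds.$$
We apply this inequality along levels $A+1=\sigma_0<\dots<\sigma_q=A+2$, with $q\ge4m/\delta$, starting from $\pi(\sigma_0,s)\le1$. Since $\eta^q\le R^{-2m}$ and $A+2+c_At\le A_1$, taking the supremum over $x$ and $R$ yields
$$\mathcal M(t)^2\le C\Big(1+\int_0^t\mathcal M^2\,ds\Big).$$
Thus $\mathcal M\le C_m$ on $[0,t_0]$, uniformly in $\rho$ and for every large $m$. By (\ref{tailE}), the bound (\ref{moments}) holds on $[0,t_0]$.

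\medskip
\noindent{\it Step 6. The energy density does not increase}

\smallskip
So far the density $A$ has been replaced by $A+3$. To recover $A$ on $[0,t_0]$ we return to (\ref{du}), this time with $c_A=0$ and with any $A<\sigma<\sigma'$. We can now use Proposition \ref{prop:words}, and in (\ref{estU}) we can take $\varepsilon$ to be an arbitrarily high power of $R^{-1}$.

Let $D_0=i[E,X]$. Inserting a partition of unity at scale one, we write $E$ and $R^2X$ as sums of local terms of total size $O(R^2)$. By Lemma \ref{lem:flux}, $D_0$ is a sum of local terms of total size $O(R^{-1})$. Hence
\begin{equation}
\|D_0^p\Psi\|\le C_pR^{-p},\qquad\|E^M\psi\|\le CR^{2M},
\label{words}
\end{equation}
where $\psi$ is any of the vectors $D_0^p\Psi$, $XD_0^p\Psi$.

We take $N=R^{1+\delta/10}$ and a real $f\in C_c^\infty$ equal to $1$ on $[-1,1]$. We denote $T=Ef(E/N^2)$ and $D=i[T,X]$. By (\ref{com2}),
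$$\|D\|\le CR^{3\delta/10},\qquad\|\ad_X^jD\|\le CR^{3\delta/10-4\delta j/5}\le C\eta^j\quad(j\ge1).$$
The second bound in (\ref{words}) shows that $(1+E)^M(E-T)\psi=O(R^{-\infty})$ for every $M$. Together with (\ref{dom}) this gives $(D-D_0)D_0^p\Psi=O(R^{-\infty})$. From the identity $D^p-D_0^p=\sum_{q<p}D^{p-1-q}(D-D_0)D_0^q$ we then get $\|D^p\Psi\|\le C_pR^{-p}$ for all $p$.

Let $D_1=Df(D/\sqrt\eta)$. As $\sqrt\eta\ge R^{-1/4}$, the last bound and Lemma \ref{lem:tools}(iii) imply
$$(D-D_1)\Psi=O(R^{-\infty}),\qquad\|D_1\|\le C\sqrt\eta,\qquad\|\ad_X^jD_1\|\le C\eta^{j/2}.$$
We now use Lemma \ref{lem:tools}(ii) for $T$, and Lemma \ref{lem:tools}(i) for $T$, $D$ and $D_1$. Up to errors $O(R^{-\infty})$ we have
$$2\Imag\langle G\Psi,E\Psi\rangle=\langle P\Psi,i[T,G]P\Psi\rangle=\langle P\Psi,DG'\Psi\rangle+O(\eta)\|P\Psi\|^2,$$
$$\langle P\Psi,DG'\Psi\rangle=\langle D\Psi,G'\Psi\rangle=\langle D_1\Psi,G'\Psi\rangle=\langle P\Psi,D_1G'P\Psi\rangle.$$
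Therefore
$$u'\le Cu+C\sqrt\eta\,\|P\Psi\|^2+O(R^{-\infty}).$$
Given $A'>A$, we iterate as in Step 5, along as many levels in $(A,A']$ as we wish. We obtain $\|\one(X>A')\Psi(t)\|=O(R^{-\infty})$ on $[0,t_0]$.

Thus the family $\{\rho(t):\rho\in\mathcal S,\ 0\le t\le t_0\}$ has energy density at most $A$. Since $t_0$ depends only on $A$ and $w$, we reach $t_*$ in finitely many steps. $\Box$

\section{Existence and uniqueness for the infinite system}

Let $\sum_{z\in\mathbb Z^2}\zeta_z^2=1$, where the $\zeta_z$ are the translates of a weight which is positive exactly on $B_1$. On $\mathcal D$ the Hamiltonian is, by dominated convergence, the sum of the self-adjoint operators
$$h_z=K_{\zeta_z},\qquad h_{zz'}=\frac12\sum_{i\ne j}\zeta_z^2(x_i)\zeta_{z'}^2(x_j)w_{ij}.$$
We label them by $S=z$ or $S=(z,z')$. We let $\Lambda_S=B(z,1)$, $J_S=1$ in the first case, and $\Lambda_S=B(z,1)\cup B(z',1)$, $J_S=(1+|z-z'|)^{-a}$ in the second. Bounded functions of $h_S$ belong to $\mathfrak A(\Lambda_S)$.

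By a {\it solution} we mean a family of states $(\omega_t)_{t\in\R}$, continuous in $t$ on each observable, such that
\begin{equation}
\omega_t(h_S^{2m})\le C_{m,t_*}J_S^{2m}\qquad\text{for all }S,\ m,\ t_*\text{ and }|t|\le t_*,
\label{class}
\end{equation}
and such that the Liouville equation holds:
\begin{equation}
\omega_t(O)=\omega_0(O)+\int_0^t\sum_S\omega_s(i[h_S,O])\,ds\qquad\text{for all }O\in\mathfrak A.
\label{liou}
\end{equation}
Each term is bounded by $2\omega_s(h_S^2)^{1/2}\|O\|$, and vanishes unless $\Lambda_S$ meets the disc where $O$ is localized. So the series converges. We first show that a solution can be computed, approximately, from its initial data in a large disc.

\begin{proposition}\label{prop:loc}
Let $0<\vartheta<1/2$. There exist self-adjoint $H_L\in\mathfrak A(B_L)$, depending only on $w$, $L$ and $\vartheta$, such that for every solution and all $O\in\mathfrak A(B_{L/4})$, $L\ge1$, $|t|\le t_*$,
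\begin{equation}
\big|\omega_t(O)-\omega_0(e^{itH_L}Oe^{-itH_L})\big|\le C\|O\|L^{4-a+2\vartheta(a-2)}.
\label{loc}
\end{equation}
The constant depends on the solution only through the constants in (\ref{class}).
\end{proposition}

\pf We may assume that $L$ is large and $\|O\|=1$. Let $\lambda=L^\vartheta$, $\ell=L^{1-2\vartheta}$ and $\tilde h_S=h_S\one(|h_S|\le\lambda J_S)$. By (\ref{class}),
\begin{equation}
\omega_s\big((h_S-\tilde h_S)^2\big)^{1/2}\le C_mJ_S\lambda^{-m}.
\label{trunc}
\end{equation}
We let $H_L$ be the sum of the $\tilde h_S$ with $\Lambda_S\subset B_L$ and $\mathrm{diam}\,\Lambda_S\le\ell$; the long bonds are separated as in \cite{MKN}. We denote $O(t)=e^{itH_L}Oe^{-itH_L}$.

By (\ref{liou}), $s\mapsto\omega_s$ is Lipschitz in the dual norm of $\mathfrak A(B_L)$. The integrand in (\ref{liou}) is a uniform limit of finite sums with truncated $h_S$, so that this map is in fact $C^1$. Therefore
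$$\frac{d}{ds}\omega_s(O(t-s))=\sum_{\Lambda_S\cap B_L\ne\emptyset}\omega_s\big(i[h_S,O(t-s)]\big)-\omega_s\big(i[H_L,O(t-s)]\big).$$
The terms with $\mathrm{diam}\,\Lambda_S>\ell$ contribute at most $CL^2\ell^{2-a}$, which is the right hand side of (\ref{loc}). In the others we replace $h_S$ by $\tilde h_S$, with a total error $O(L^{-\infty})$. After the cancellation with $H_L$ there remain commutators $[\tilde h_S,O(t-s)]$ with $\mathrm{dist}(\Lambda_S,B_{L/4})\ge L/2$, and for these terms $\sum\|\tilde h_S\|\le C\lambda L^2$.

Let $c_S(t)$ be the supremum of $\|[Q,O(t)]\|$ over the unit ball of $\mathfrak A(\Lambda_S)$. We use the integral inequality of Lieb and Robinson \cite{LR}, in the form of \cite{NOS}:
$$c_S(t)\le c_S(0)+2\sum_{S'}\|\tilde h_{S'}\|\Big|\int_0^tc_{S'}(s)\,ds\Big|.$$
Here $S'$ runs over the terms of $H_L$ with $\Lambda_{S'}\cap\Lambda_S\ne\emptyset$. The inequality follows from the Jacobi identity, and requires only that the terms are bounded and that disjoint algebras commute. For each $S$ we have $\sum_{S'}\|\tilde h_{S'}\|\le C\lambda$. Starting from one of the remaining $S$, we can iterate $q=\lfloor L/(2\ell)\rfloor$ times before meeting a non-zero initial value. Hence
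$$c_S(t)\le2(C\lambda t_*)^q/q!=O(L^{-\infty}),$$
because $q$ is of order $\lambda^2$. An integration in $s$ gives (\ref{loc}). $\Box$

\medskip
We call a state $\omega_0$ {\it admissible} if there is a sequence $(\rho_n)$ of regular density matrices, with energy density at most $A$ for some $A$, such that $\Tr\rho_nO\to\omega_0(O)$ for all $O\in\mathfrak A$.

\begin{theorem}\label{thm:dyn}
Assume (\ref{w}). For bosons or fermions, every admissible state $\omega_0$ is the initial value of a unique solution $(\omega_t)_{t\in\R}$ of (\ref{class}), (\ref{liou}). For every sequence $(\rho_n)$ as above and every $O\in\mathfrak A$,
\begin{equation}
\omega_t(O)=\lim_{n\to\infty}\Tr\big(e^{-itH}\rho_ne^{itH}O\big),
\label{limit}
\end{equation}
locally uniformly in $t$. Each $\omega_t$ is admissible, with the same $A$, and the maps $\omega_0\mapsto\omega_t$ form a one-parameter group.
\end{theorem}

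\pf We fix $\vartheta$ so small that the exponent in (\ref{loc}) is negative. Letting $L\to\infty$ in (\ref{loc}) gives the uniqueness.

By Theorem \ref{thm:prop} and Proposition \ref{prop:words}, each $\rho_n(t)$ defines a solution, with constants in (\ref{class}) that are independent of $n$. For fixed $L$, the set $\{e^{itH_L}Oe^{-itH_L}:|t|\le t_*\}$ is compact in $\mathfrak A(B_L)$, so that the initial states converge uniformly on it. Then (\ref{loc}) shows that the sequence in (\ref{limit}) is Cauchy, uniformly for $|t|\le t_*$.

The limit is a state, because a pointwise limit of a sequence of normal states on a von Neumann algebra is normal \cite[Corollary III.5.2]{Ta}. The bounds (\ref{class}) pass to the limit for truncations of $h_S$, and then for $h_S$ by monotone convergence. So does (\ref{liou}), because by (\ref{trunc}) its series is approximated by finite sums of bounded commutators, uniformly in $n$. Finally, the sequence $(\rho_n(t))$ has energy density at most $A$ by Theorem \ref{thm:prop}, and the group property follows from the uniqueness. $\Box$

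\medskip
We end with a class of admissible states. It includes crystals with arbitrary vacancies and arbitrary bounded velocities, and the density can be as large as we wish.

\begin{proposition}\label{prop:ex}
For each $z\in\mathbb Z^2$ let $\psi_z$ be a normalized smooth wave function of $n_z\le\bar n$ particles, with the chosen statistics. Assume that on its support the particles lie in $B(z,1/3)$, at mutual distances at least $d_0>0$, and that each derivative of $\psi_z$ is bounded uniformly in $z$. Then the product state $\bigotimes_z\psi_z$ is admissible.
\end{proposition}

\pf Let $\rho_n$ be the projection on the product over $|z|\le n$. For $O\in\mathfrak A$ the sequence $\Tr\rho_nO$ is eventually constant. On this tensor product $E_{x,R}$ is a sum of terms $e_z$ and $e_{zz'}$, with $z,z'\in B(x,2R+1)$, which act on one and on two factors and preserve the supports. A product $e_{S_1}\cdots e_{S_p}$ has expectation at most $C_pJ_{S_1}\cdots J_{S_p}$ in modulus. In particular the mean energy is at most $AR^2$ for some $A$.

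We subtract from each term its expectation and expand the central moment of order $2m$. A product has expectation zero if one of its factors shares no site with the others. The remaining products have at most $m$ connected components, and the sum over each component is $O(R^2)$. This gives (\ref{fluct}) with $\epsilon=1$. $\Box$

\appendix
\section{The elliptic estimates}

\noindent{\it Reduction to smooth coefficients.} For small $\kappa>0$ we replace $w$, and the weight $\phi$ of Proposition \ref{prop:op}, by
$$w_\kappa=(1-\chi_{0,\kappa})w+\kappa^{-k}\chi_{0,\kappa},\qquad\phi_\kappa=\kappa+(1-\kappa)\phi.$$
The inner weight $\chi=\chi_{x,R}$ of part (ii) is unchanged. The potential $w_\kappa$ satisfies (\ref{w}) uniformly in $\kappa$, with $(|x|^2+\kappa^2)^{1/2}$ in place of $|x|$ in the bounds. The proof of Lemma \ref{lem:stab} applies to it for $\kappa\le d$, and we understand that $b$ was chosen to suit these potentials too. The new operator $Y$ is uniformly elliptic with smooth bounded coefficients, so all the computations below can be made in $H^\infty(\R^{2n})$.

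It is enough to prove Proposition \ref{prop:op} for these operators, uniformly in $\kappa$. Indeed, the forms of $X$ and $Y$ converge on the core described in Section 2. They also satisfy $q(\psi)\le\liminf q_\kappa(\psi_\kappa)$ whenever $\psi_\kappa\rightharpoonup\psi$, since the coefficients converge locally uniformly away from the collisions. These two properties imply strong resolvent convergence \cite[Theorem 2.4.1]{Mo}. Then (\ref{ell}) and (\ref{dom}) pass to the limit by lower semicontinuity, applied to $(1+Y_\kappa)^{-M}\psi$. The bounds (\ref{com}) and (\ref{comU}) are equivalent to bounds on the finite differences of $s\mapsto e^{isX}Te^{-isX}$, for the corresponding $T$, and these are stable under strong limits. From now on we omit $\kappa$, and write $r_{ij}=(|x_i-x_j|^2+\kappa^2)^{1/2}$.

\medskip
\noindent{\it Derivatives of the potential.} Let $\mu$ run over the $2n$ coordinates. If $\mu$ is a coordinate of the particle $i$, we denote $Z_\mu=N^{-1}\phi_i\partial_\mu$. Then $Z_\mu^*=-Z_\mu-N^{-1}\partial_\mu\phi_i$ and
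$$1+Y=\sum_\mu Z_\mu^*Z_\mu+V,\qquad V=1+N^{-2}W_\phi.$$
For a string $I=(\mu_1,\dots,\mu_q)$ we write $Z_I=Z_{\mu_1}\cdots Z_{\mu_q}$ and $|I|=q$, and we let $Z^q\psi=(Z_I\psi)_{|I|=q}$. Fields of different particles commute. For the same particle, $[Z_\mu,Z_\nu]$ is $N^{-1}$ times a combination of the fields of that particle, with smooth bounded coefficients.

Let $c_{ij}$ be $\phi_i\phi_jw_{ij}$ or, in the setting of part (ii), one of $\chi_i\chi_jw_{ij}$ and $R\beta_{ij}$. Then
$$|Z_Ic_{ij}|\le C\phi_i\phi_jv(r_{ij})\,N^{-|I|}\Big(1+\frac{\phi_i+\phi_j}{r_{ij}}\Big)^{|I|}.$$
Indeed, a field $Z_\mu$ never removes a factor $\phi_i$ or $\phi_j$, and each derivative of $w$ comes with a new such factor. For $R\beta_{ij}$ we also use that $R|\chi_i-\chi_j|\le Cr_{ij}$, and that a field applied to $R(\chi_i-\chi_j)$ replaces this bound by $CN^{-1}(\phi_i+\phi_j)$. Since $\phi$ is Lipschitz and $\min(\phi_i,\phi_j)\le(\phi_i\phi_j)^{1/k}$, Lemma \ref{lem:stab} gives
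$$N^{-1}\Big(1+\frac{\phi_i+\phi_j}{r_{ij}}\Big)\le CN^{-1}\big(1+W_\phi^{1/k}\big)\le ChV^{1/2}.$$
Each $c_{ij}$ depends on four coordinates only. Summing over the pairs we get
\begin{equation}
N^{-2}\sum_{i\ne j}\sum_{|I|=q}|Z_Ic_{ij}|\le Ch^qV^{1+q/2}.
\label{pair}
\end{equation}
We also have $\sum_{|I|=q}|Z_In_\phi|\le CN^{-q}n_\phi$. By the chain rule, for all real $s$,
\begin{equation}
\sum_{|I|=q}|Z_IV^s|\le Ch^qV^{s+q/2}.
\label{symb}
\end{equation}
These bounds are in $\ell^1$ with respect to the indices. This is what makes the estimates below independent of $n$.

\medskip
\noindent{\it The Sobolev norms.} For scalar or tensor valued functions we denote
$$|\psi|_m=\sum_{j\le m}V^{(m-j)/2}|Z^j\psi|,\qquad\|\psi\|_m=\big\||\psi|_m\big\|_{L^2}.$$

\begin{lemma}\label{lem:sob}
For all $m\ge0$,
\begin{equation}
\|\psi\|_m\le C\|(1+Y)^m\psi\|\le C'\|\psi\|_{2m},\qquad\Big\|\sum_\mu Z_\mu^*u_\mu\Big\|_m\le C\|u\|_{m+1}.
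\label{sob}
\end{equation}
\end{lemma}

\pf Let $D=V^sZ^j$, with $j\le m$ and $s=(m-j)/2$. We claim that
\begin{equation}
|[Y,D]\psi|\le ChV^{1/2}|\psi|_{m+1}.
\label{YD}
\end{equation}
The commutator has three parts. By (\ref{symb}), the part $[\sum Z_\mu^*Z_\mu,V^s]Z^j\psi$ is bounded by
$$Ch\big(V^{s+1/2}|Z^{j+1}\psi|+V^{s+1}|Z^j\psi|\big),$$
and the part $V^s[V,Z^j]\psi$ is bounded by $C\sum_{q=1}^jh^qV^{s+1+q/2}|Z^{j-q}\psi|$. For the third part, $[\sum Z_\mu^*Z_\mu,Z_I]$ is a sum of a bounded number of terms $N^{-1}cZ_{I'}$, with $c$ bounded and $|I'|\le j+1$. The string $I'$ involves exactly the same particles as $I$, because the one-particle commutators annihilate the constants. Thus each $I'$ comes from a bounded number of strings $I$, and this part is bounded by $CN^{-1}V^s\sum_{q\le j+1}|Z^q\psi|$. This proves (\ref{YD}).

Since $\langle D\psi,(1+Y)D\psi\rangle=\|ZD\psi\|^2+\|V^{1/2}D\psi\|^2$, summing over $j$ we get
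$$\|\psi\|_{m+1}^2\le C\|\psi\|_m\|(1+Y)\psi\|_m+Ch\|\psi\|_{m+1}^2.$$
If $N$ exceeds a constant $N_m$, the last term is absorbed, and $\|\psi\|_{m+1}\le C\|(1+Y)\psi\|_m$. The first inequality in (\ref{sob}) follows by induction for large $N$. For smaller $N\ge1$, both of its sides are comparable with their values at a fixed large $N$.

For the last inequality, an integration by parts gives
$$\Big\|\sum_\mu Z_\mu^*u_\mu\Big\|^2=\sum_{\mu,\nu}\langle Z_\nu u_\mu,Z_\mu u_\nu\rangle+\sum_{\mu,\nu}\langle u_\mu,[Z_\mu,Z_\nu^*]u_\nu\rangle\le C\|u\|_1^2,$$
since only coordinates of the same particle contribute to the second sum. For general $m$ we write
$$D\sum_\mu Z_\mu^*u_\mu=\sum_\mu Z_\mu^*Du_\mu+\sum_\mu[D,Z_\mu^*]u_\mu.$$
The first term has norm at most $C\|Du\|_1\le C\|u\|_{m+1}$. The second is pointwise at most $C|u|_{m+1}$. This follows from (\ref{symb}) and from the same counting as before: for a term $Z_{I'}u_\mu$ coming from $[Z_I,Z_\mu^*]$, the string $(I',\mu)$ involves the same particles as $I$.

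Taking $u=Z\psi$ we obtain $\|(1+Y)\psi\|_m\le C\|\psi\|_{m+2}$, and hence the middle inequality. $\Box$

\medskip
For $N=1$, the first inequality in (\ref{sob}) is (\ref{ell}).

\section{Proof of estimates (\ref{dom}), (\ref{com}) and (\ref{comU})}

We call an operator $D$ {\it tame} if for every $m$ there exists $M$ such that $\|D\psi\|_m\le C\|\psi\|_M$, uniformly in all the parameters. Products of tame operators are tame. Let $\mathcal P$ be the class of sums of a bounded number of operators of the following two types.

\smallskip
(a) $N^{-\max(|\alpha|,2)}\sum_ic(x_i)\partial_i^\alpha$, where $c$ has bounded derivatives and is supported in $\mathrm{supp}\,\chi$. Near this set we have $Z_\mu=N^{-1}\partial_\mu$.

\smallskip
(b) $\sum_{|I|=q}c_IZ_I$, where $\sum_I\sum_{|I'|=j}|Z_{I'}c_I|\le C_jh^jV^{M_j}$ for all $j\ge0$.

\begin{lemma}\label{lem:class}
The elements of $\mathcal P$ are tame, and $[\mathcal P,\mathcal P]\subset h\mathcal P$. Moreover,
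$$X\in\mathcal P,\qquad U\in\mathcal P,\qquad[X,Y]\in(NR)^{-1}\mathcal P.$$
\end{lemma}

\pf Type (b) is tame by the Leibniz rule. The number of particles in $\mathrm{supp}\,\chi$ is at most $CN^2V$, so type (a) with $\alpha=0$ is also of type (b). If $|\alpha|\ge1$, we move one derivative to the left. Applied to $\psi$, the operator then equals $\sum_\mu Z_\mu^*u_\mu$ plus a term of type (a) of lower order. Here $u$ has one component for each particle, namely
$$-N^{1-\max(|\alpha|,2)}c(x_i)\partial_i^{\alpha'}\psi,\qquad|\alpha'|=|\alpha|-1.$$
We have $\|u\|_{m+1}\le C\|\psi\|_{m+1+|\alpha|}$; for $\alpha'=0$ this uses the bound on the number of particles again. By (\ref{sob}) and induction on $|\alpha|$, type (a) is tame.

The commutator of two operators of type (a) is a one-particle operator of order at most $|\alpha|+|\alpha'|-1$. It is $N^{-1}$ times a sum of operators of type (a).

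A commutator in which at least one operator is of type (b) has two kinds of terms. In the first kind, a field falls on a coefficient $c_I$. By the definition of (b) this gains a factor $h$, with the index of that field summed in $\ell^1$; this also takes care of the sum over $i$ in type (a). In the second kind, one commutes two operators acting on the same particle, which occurs in $I$. This gains $N^{-1}\le h$, and there are at most $|I|$ choices of the particle. In both cases we get $h$ times an operator of type (b).

The one-particle terms of $X$ are of type (a), and its pair terms are of type (b) by (\ref{pair}). The function $U$ is of type (b) by assumption. For $X=N^{-2}E_\chi$ we use Lemma \ref{lem:flux}. The first sum there has order at most three, and each of its coefficients contains a derivative of $\chi$, hence a factor $R^{-1}$. After division by $N^4$ it is $(NR)^{-1}$ times a sum of operators of type (a). The second sum, divided by $N^4$, is $(NR)^{-1}$ times a sum of operators of type (b), by (\ref{pair}) with $c_{ij}=R\beta_{ij}$. For $X=N^{-2}n_\chi$ the commutator is $N^{-4}\sum_i[\chi_i,-\Delta_i]$, which is treated like the first sum. $\Box$

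\medskip
Estimate (\ref{dom}) follows from the tameness of $X$ and from (\ref{sob}). By (\ref{sob}) we also have
\begin{equation}
\|(Y-z)^{-1}\psi\|_m\le C|\Imag z|^{-1}\|\psi\|_{2m},\qquad\|f(Y)\psi\|_m\le C\|\psi\|\quad(f\in C_c^\infty).
\label{res}
\end{equation}
Lemma \ref{lem:class} gives $\ad_X^jY\in(NR)^{-1}h^{j-1}\mathcal P$ for $j\ge1$. The operator $\ad_X^j(Y-z)^{-1}$ is a sum of products of resolvents and of $q\ge1$ such commutators, with total order $j$. Each product carries the factor
$$(NR)^{-q}h^{j-q}\le(NR)^{-1}h^{j-1}.$$
We use the Helffer--Sj\"ostrand formula $f(Y)=\pi^{-1}\int\bar\partial\tilde f(z)(Y-z)^{-1}\,d^2z$, where $\tilde f$ is a compactly supported extension of $f$ with $\bar\partial\tilde f=O(|\Imag z|^{j+1})$, see \cite[Section 2.2]{Da}. It shows that $\ad_X^jf(Y)$ is $(NR)^{-1}h^{j-1}$ times a tame operator. The same holds for its adjoint, which is equal to it up to a sign.

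It remains to pass from tameness to a bound in norm. We take real $f_1,f_2\in C_c^\infty$ with $f_1=1$ on $\mathrm{supp}\,f$ and $f_2=1$ on $\mathrm{supp}\,f_1$. We apply the Leibniz rule to $f(Y)=f(Y)f_1(Y)^{j+1}$. In each term at least one factor $f_1(Y)$ is not differentiated. The term therefore has the form
$$(NR)^{-1}h^{j-1}\,D_1f_2(Y)\cdot f_1(Y)D_2,$$
with $D_1$ and $D_2^*$ tame. By (\ref{res}), the operators $D_1f_2(Y)$ and $D_2^*f_1(Y)$ are uniformly bounded. This proves (\ref{com}). Since $\ad_X^jU\in h^j\mathcal P$ and $(NR)^{-1}\le h$, the same argument applied to $Uf(Y)f_1(Y)^{j+1}$ proves (\ref{comU}). In both cases the operator and its adjoint map $L^2$ into $H^\infty$, so the conjugation by $e^{isX}$ is smooth in norm, with derivatives given by these commutators. This finishes the proof of Proposition \ref{prop:op}. $\Box$

\begin{thebibliography}{99}

\bibitem{BR} O. Bratteli and D. W. Robinson, {\it Operator Algebras and Quantum Statistical Mechanics 2}, second edition, Springer, 1997.

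\bibitem{Bu} D. Buchholz, The resolvent algebra of non-relativistic Bose fields: observables, dynamics and states, Comm. Math. Phys. 362 (2018).

\bibitem{CMP} E. Caglioti, C. Marchioro and M. Pulvirenti, Non-equilibrium dynamics of three-dimensional infinite particle systems, Comm. Math. Phys. 215 (2000).

\bibitem{Da} E. B. Davies, {\it Spectral Theory and Differential Operators}, Cambridge University Press, 1995.

\bibitem{DLL} A. Deuchert, J. Lampart and M. Lemm, Dynamics and equilibrium states of infinite systems of lattice bosons, arXiv:2505.13170.

\bibitem{FLS} J. Faupin, M. Lemm and I. M. Sigal, Maximal speed for macroscopic particle transport in the Bose--Hubbard model, Phys. Rev. Lett. 128 (2022), 150602.

\bibitem{FD} J. Fritz and R. L. Dobrushin, Non-equilibrium dynamics of two-dimensional infinite particle systems with a singular interaction, Comm. Math. Phys. 57 (1977).

\bibitem{GNRS} M. Gebert, B. Nachtergaele, J. Reschke and R. Sims, Lieb--Robinson bounds and strongly continuous dynamics for a class of many-body fermion systems in $\R^d$, Ann. Henri Poincar\'e 21 (2020).

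\bibitem{HLS} B. Hinrichs, M. Lemm and O. Siebert, On Lieb--Robinson bounds for a class of continuum fermions, arXiv:2310.17736.

\bibitem{KVS} T. Kuwahara, T. V. Vu and K. Saito, Effective light cone and digital quantum simulation of interacting bosons, Nature Commun. 15 (2024).

\bibitem{La} O. E. Lanford III, The classical mechanics of one-dimensional systems of infinitely many particles. I. An existence theorem, Comm. Math. Phys. 9 (1968).

\bibitem{LLS} M. Lemm, H. Lu and H. P. Singh, Lieb--Robinson bound for one-dimensional continuum fermions, arXiv:2611.11655.

\bibitem{LR} E. H. Lieb and D. W. Robinson, The finite group velocity of quantum spin systems, Comm. Math. Phys. 28 (1972).

\bibitem{MKN} T. Matsuta, T. Koma and S. Nakamura, Improving the Lieb--Robinson bound for long-range interactions, Ann. Henri Poincar\'e 18 (2017).

\bibitem{Mo} U. Mosco, Composite media and asymptotic Dirichlet forms, J. Funct. Anal. 123 (1994).

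\bibitem{NOS} B. Nachtergaele, Y. Ogata and R. Sims, Propagation of correlations in quantum lattice systems, J. Stat. Phys. 124 (2006).

\bibitem{NT} H. Narnhofer and W. Thirring, Quantum field theories with Galilei-invariant interactions, Phys. Rev. Lett. 64 (1990).

\bibitem{Pa} Y. M. Park, Quantum statistical mechanics for superstable interactions: Bose--Einstein statistics, J. Stat. Phys. 40 (1985).

\bibitem{Ru} D. Ruelle, {\it Statistical Mechanics: Rigorous Results}, Benjamin, 1969.

\bibitem{Si1} O. Siebert, On the thermodynamic limit of interacting fermions in the continuum, arXiv:2409.10495.

\bibitem{Si2} O. Siebert, Discontinuity of continuum fermion dynamics, arXiv:2609.34402.

\bibitem{Ta} M. Takesaki, {\it Theory of Operator Algebras I}, Springer, 1979.

\end{thebibliography}

\end{document}
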